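\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\usepackage{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}

\title[The entropy threshold for ancient flows]{Ancient low entropy flows, Gaussian width, and genus one shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we determine how far the Choi-Haslhofer-Hershkovits classification of ancient low entropy flows in $\R^3$ extends. We prove that the optimal entropy threshold equals a five-parameter min-max width of Gaussian space, and that this width exceeds $\pi/2$. In particular, planes, round spheres, round cylinders, bowl solitons and ancient ovals are the only ancient, unit-regular, cyclic, integral Brakke flows with entropy at most $\pi/2$. We also show that every shrinker that realizes the threshold has genus one, at most two ends, and Morse index five. The main difficulty comes from noncompact shrinkers, whose canonical families degenerate to an unknown cone. We close these families up through surfaces of genus zero, for which no entropy bound is needed.
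\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Singularities of the mean curvature flow $(\partial_t x)^\perp=\mathbf{H}$ of surfaces in $\R^3$ are modelled on ancient solutions. These can be ordered by the Colding-Minicozzi entropy \cite{CM},
\begin{equation}
\Ent[M]=\sup_{y\in\R^3,\,\sigma>0}F\big(\sigma^{-1}(M-y)\big),\qquad F(M)=\frac{1}{4\pi}\int_M e^{-|x|^2/4},
\end{equation}
where for a flow one also takes the supremum over time. The plane, the sphere and the cylinder have entropy $1$, $4/e$ and $\Lambda:=\sqrt{2\pi/e}\sim 1.520$, respectively. We call these three shrinkers \emph{standard}.

Choi-Haslhofer-Hershkovits \cite{CHH} showed that there are exactly five kinds of ancient flows with entropy at most $\Lambda$, and deduced the mean convex neighborhood conjecture. Their analysis of flows that emerge from a cylinder was extended to higher dimensions by Choi-Haslhofer-Hershkovits-White \cite{CHHW} and Bamler-Lai \cite{BL}, and to higher codimension by Colding-Minicozzi \cite{CM_complexity}. None of these results raises the entropy bound.

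As observed in \cite[Cor. 1.4]{CHH}, the classification remains valid below
\begin{equation}
\Upsilon:=\inf\{\Ent[\Sigma]\,|\,\Sigma\subset\R^3\textrm{ is a nonstandard smooth embedded shrinker}\}.
\end{equation}
Bernstein-Wang \cite{BW} proved that $\Upsilon>\Lambda$, by a compactness argument that gives no value for the gap. On the other side, $\Upsilon<2$ by Drugan-Nguyen \cite{DN}, and Chu-Sun \cite{ChuSun} found a genus one shrinker with less entropy than a shrinking doughnut. In the present paper, we give a variational formula for $\Upsilon$, an explicit lower bound, and the genus and index of the shrinkers that attain it.

\subsection{The optimal entropy threshold}

For $K\subset\R^3$ let $F(K)$ be the Gaussian area of its reduced boundary. Let $X_c$ be the space of all sets with $F(K)\leq c$, with the $L^1_{\mathrm{loc}}$-topology. A map $G:X_c\to S^4$ is \emph{odd} if $G(\R^3\setminus K)=-G(K)$.

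\begin{definition}[Gaussian width]
We set
\begin{equation}
\omega:=\sup\{c\,|\,\textrm{there is a continuous odd map }X_c\to S^4\}.
\end{equation}
\end{definition}

This is the fifth min-max width of Gaussian space, defined with the Krasnoselskii genus. Our main theorem is:

\begin{theorem}[classification up to the width]\label{thm_main}
We have $\omega>\pi/2$. Every ancient, unit-regular, cyclic, integral Brakke flow in $\R^3$ with entropy less than $\omega$, and in particular every such flow with entropy at most $\pi/2\sim1.571$, is
\begin{itemize}
\item a flat plane, or
\item a round shrinking sphere or cylinder, or
\item a translating bowl soliton, or
\item an ancient oval.
\end{itemize}
The threshold is optimal: there is a nonstandard smooth embedded shrinker with entropy $\omega$. In other words, $\Upsilon=\omega$.
\end{theorem}

\subsection{Least entropy shrinkers and uniqueness}

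The next theorem describes the first new singularity models.

\begin{theorem}[least entropy shrinkers]\label{thm_genus}
Every smooth embedded shrinker in $\R^3$ with entropy $\omega$ has genus one, at most two ends, and Morse index five.
\end{theorem}

Here the index is that of $F$, so it counts translations and dilations. It follows that every ancient flow as in Theorem \ref{thm_main} with entropy equal to $\omega$ emerges from a shrinker of genus one. For flows of closed surfaces we obtain:

\begin{corollary}[uniqueness]\label{cor_unique}
If a closed embedded surface in $\R^3$, of any genus, has entropy less than $\omega$, then its mean curvature flow has only spherical and cylindrical singularities, and its level set flow does not fatten.
\end{corollary}

We do not compute the numerical value of $\omega\in(\pi/2,2)$. We also do not decide whether the shrinker in Theorem \ref{thm_genus} is unique, or whether it is compact.

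Let us indicate the closest earlier ideas. A five-parameter canonical family whose degree is the genus is the heart of the proof of the Willmore conjecture by Marques-Neves \cite{MN}, and the constant $\pi/2=2\pi^2/4\pi$ comes from their theorem. Canonical families in Gaussian space were introduced by Ketover-Zhou \cite{KZ}, and Bernstein \cite{Bernstein} compared entropy with conformal volume. Flows on one side of a shrinker go back to \cite{CIMW,BW}, and their loss of genus is a key point in Chodosh-Choi-Mantoulidis-Schulze \cite{CCMS}. Tracking loops in the complement of a flow is due to White \cite{White_topology}, and Chu-Sun \cite{ChuSun} used it to play inward and outward necks against each other. Estimating the index by harmonic forms is due to Ros \cite{Ros}; see Impera-Rimoldi-Savo \cite{IRS} for shrinkers.

\subsection{Outline of the proofs}

In Section \ref{sec_odd}, we use the Allen-Cahn energy to construct odd maps $X_c\to S^4$, first for $c<\pi/2$ by comparison with $S^3$, and then for all $c<\Upsilon$. The main task is to show that there is no such map $G$ for $c=\Upsilon$.

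In Section \ref{sec_models}, we study two classes of sets. Near the time slices of the five known flows, we compare $G$ with an explicit map $J$ whose degree counts handle attachments. Over families of genus zero domains, we show that $G$ extends however large their Gaussian area is. This uses the multiplicity one theorem of Bamler-Kleiner \cite{BK}.

In Section \ref{sec_shrinker}, we take a shrinker $\Sigma$ of entropy $\Upsilon$ and genus $g$, push it to either side, and let it flow. One flow loses all its genus through inward necks, and the other through outward necks.

In Section \ref{sec_degree}, we join the ends of the two flows through genus zero domains. Translating and dilating the resulting loop gives a five-parameter family. On its boundary $G$ has degree zero while $J$ has degree $\pm g$, which is a contradiction. In Section \ref{sec_conclusion}, we deduce the results stated above.

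\section{Preliminaries}

\subsection{Sets and boundary flows}

Let $\cB$ be the convex set of measurable functions $w:\R^3\to[-1,1]$, with the Gaussian $L^1$-metric. We identify a set $K$ with $2\chi_K-1\in\cB$. Then $F$ is lower semicontinuous and $X_c$ is compact. We write
\begin{equation}
K^{y,\sigma}=\sigma^{-1}(K-y),\qquad w^{y,\sigma}(x)=w(y+\sigma x).
\end{equation}
If $\Psi$ is a $(1+\eps)$-bi-Lipschitz diffeomorphism of $\R^3$, then a change of variables gives
\begin{equation}\label{eq_bilip}
F\big(\Psi(K)^{\Psi(y),\sigma}\big)\leq(1+\eps)^4F\big(K^{y,(1+\eps)\sigma}\big).
\end{equation}

For Brakke flows we follow \cite[Sec. 2]{CHH}. A \emph{boundary flow} is a unit-regular integral Brakke flow $\{\mu_t\}$ together with sets $K(t)$ such that
\begin{itemize}
\item $\chi_{K(t)}(x)$ is locally constant off the space-time support, and
\item for a.e. $t$, the boundary of $K(t)$ is the mod $2$ chain associated to $\mu_t$.
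\end{itemize}
Elliptic regularization produces a boundary flow starting at any compact smooth domain \cite{Ilmanen,White_currents}. After the initial time, supports of Brakke flows converge locally in the Hausdorff sense when the flows converge, and their time slices are null sets. Together with \cite{White_currents}, this shows that $t\mapsto K(t)\in\cB$ is continuous, that subsequential limits of boundary flows are boundary flows, and that the sets converge in $\cB$ at each such time. For a boundary flow starting at time $-1$, the \emph{rescaled flow} is
\begin{equation}
K_\tau=e^{\tau/2}K(-e^{-\tau})\qquad(\tau\geq0).
\end{equation}
By Huisken's monotonicity formula, $F(K_\tau)\leq F(K_0)$ and $\Ent[K_\tau]\leq\Ent[K_0]$.

\subsection{Known results}

We will use the following facts. Shrinkers are smooth and properly embedded.

\begin{enumerate}
\item[(F1)] We have $\Lambda<\Upsilon<2$ \cite{BW,DN}. An ancient, unit-regular, cyclic, integral Brakke flow in $\R^3$ with entropy less than $\Upsilon$ is one of the flows listed in Theorem \ref{thm_main} \cite[Cor. 1.4]{CHH}. These flows are convex and rotationally symmetric, and have entropy at most $\Lambda$.
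\item[(F2)] A cyclic stationary integral two-varifold in a three-manifold with all densities less than $2$ is a smooth embedded surface, by \cite[Lem. 3.1]{CHH} and Allard's theorem. By monotonicity, this applies in $S^3$ if the mass is less than $8\pi$, and to $F$-stationary varifolds if $F<2$.
\item[(F3)] A nonstandard shrinker has positive genus \cite{Brendle}. Its mean curvature changes sign, and it does not split off a line \cite{CM}.
\item[(F4)] If a shrinker $\Sigma$ does not split off a line, then outside any neighborhood of $(y,\sigma)=(0,1)$ the supremum of $F(\Sigma^{y,\sigma})$ is less than $F(\Sigma)$ \cite[Lem. 7.10]{CM}.
\item[(F5)] Each end of a shrinker of finite topology is smoothly asymptotic to a regular cone or to a round cylinder \cite{Wang}.
\item[(F6)] The level set flow of a smooth embedded two-sphere in $\R^3$ is the support of a multiplicity one Brakke flow that has only spherical and cylindrical singularities \cite{BK}; see also \cite[Sec. 8.2]{CHH}.
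\item[(F7)] A closed embedded minimal surface in $S^3$ with area less than $2\pi^2$ is a great sphere \cite{Almgren,MN}.
\end{enumerate}

\section{Construction of odd maps}\label{sec_odd}

\subsection{Lowering the perimeter}

In this subsection, $(M,\mathfrak m)$ is either the round $S^3$, or $\R^3$ with the measure $(4\pi)^{-1}e^{-|x|^2/4}dx$. Let $P$ be the corresponding perimeter, and let $X_c(M)=\{P\leq c\}$. Minimal surfaces and their areas are understood with the weight.

\begin{lemma}[deformation]\label{lem_deform}
Let $0<a<b$, where $b<8\pi$ if $M=S^3$ and $b<2$ if $M=\R^3$. Suppose that no smooth properly embedded minimal surface in $M$ has area in $[a,b]$. Then for every $c<b$ there is a continuous odd map from $X_c(M)$ into any given $L^1$-neighborhood of $X_a(M)$.
\end{lemma}

\begin{proof}
Let $\phi$ be the standard normal density, $\Phi$ its distribution function, and $I=\phi\circ\Phi^{-1}$. Let $T_t$ be the heat semigroup of $(M,\mathfrak m)$, and set $\eps=\sqrt{2t}$. Since the Bakry-\'Emery curvature is nonnegative, the inequalities of Bakry-Ledoux \cite{BakryLedoux} give, for smooth $f$ with values in $[0,1]$,
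\begin{equation}
\eps|\nabla T_tf|\leq I(T_tf)\leq T_t\sqrt{I(f)^2+\eps^2|\nabla f|^2}.
\end{equation}
Approximating $\chi_K$, we see that $v=\Phi^{-1}(T_t\chi_K)$ satisfies
\begin{equation}\label{eq_BL}
\eps|\nabla v|\leq1,\qquad \int\phi(v)\,d\mathfrak m\leq\eps P(K).
\end{equation}
Let $q(v)=\int_0^v\sqrt\phi$ and $m=q(\infty)$, and define $W_0$ on $[-m,m]$ by $W_0\circ q=\phi/2$. Then $\int_{-m}^m\sqrt{2W_0}=1$, and $W_0(u)/(m-u)^2\to\infty$ as $u\to m$. Hence we can choose a smooth even double-well potential $W$, with nondegenerate wells $\pm m$ and quadratic at infinity, such that $W\leq W_0$ on $[-m,m]$ and $\kappa:=\int_{-m}^m\sqrt{2W}>c/b$. Set
\begin{equation}
E_\eps(u)=\frac1\kappa\int e_\eps\,d\mathfrak m,\qquad e_\eps=\frac\eps2|\nabla u|^2+\frac{W(u)}{\eps}.
\end{equation}
By \eqref{eq_BL}, the odd map $K\mapsto q(v)$ sends $X_c(M)$ into $\{E_\eps\leq b\}$. It is continuous into $H^1(\mathfrak m)$ by dominated convergence.

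We claim that for small $\eps$ the functional $E_\eps$ has no critical value in $[a,b]$. Otherwise, take such critical points with $\eps\to0$. They satisfy $|u|\leq m$. By Hutchinson-Tonegawa \cite{HT} (see \cite{Guaraco} for manifolds), the energy measures subconverge locally to a stationary integral varifold, whose multiplicity is odd almost exactly on the reduced boundary of the limiting set. In particular, it is cyclic. In the Gaussian case we apply this local result to $S^1$-invariant solutions on $(\R^3\times S^1,dx^2+e^{-|x|^2/2}d\theta^2)$. No energy escapes to infinity, since the domain variation by the position vector gives
\begin{equation}
\int\big(3-\tfrac12|x|^2\big)e_\eps\,d\mathfrak m=\int\eps|\nabla u|^2\,d\mathfrak m\geq0.
\end{equation}
Thus the limit has area in $[a,b]$, and it is smooth by (F2). This contradicts our assumption.

Since $H^1(\mathfrak m)\subset L^2(\mathfrak m)$ is compact, $E_\eps$ satisfies the Palais-Smale condition. The equivariant deformation lemma now gives a continuous odd map $\{E_\eps\leq b\}\to\{E_\eps\leq a\}$. Finally, by the compactness and lower bound of Modica-Mortola \cite{Modica}, if $\eps$ is small and $E_\eps(u)\leq a$, then $u/m$, truncated at $\pm1$, lies in the given neighborhood of $X_a(M)$.
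\end{proof}

\subsection{Comparison with the three-sphere}

\begin{proposition}[spherical odd map]\label{prop_sphere}
For every $c<2\pi^2$ there is a continuous odd map $X_c(S^3)\to S^4$.
\end{proposition}

\begin{proof}
If $a>4\pi$ is close to $4\pi$, then the linear map $w\mapsto\int_{S^3}(1,x)\,w\in\R^5$ does not vanish on $X_a(S^3)$ (c.f. the detection gap in \cite{OpenAI}). Indeed, otherwise we would find in the limit a set with half the volume, barycenter zero, and perimeter at most $4\pi$. By the isoperimetric inequality this set would be a hemisphere, whose barycenter is not zero. Now apply Lemma \ref{lem_deform} with $\max\{a,c\}<b<2\pi^2$, using (F7).
\end{proof}

Let $\psi:\R^3\to S^3$ be the rotationally symmetric map whose polar angle $\vartheta$ at radius $\rho$ is given by $\cos\vartheta=2e^{-\rho^2/4}-1$. It is a diffeomorphism onto the complement of a point. The pairwise products of its singular values are
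\begin{equation}
\frac{\vartheta'\sin\vartheta}{\rho}=e^{-\rho^2/4},\qquad
\frac{\sin^2\vartheta}{\rho^2}=e^{-\rho^2/4}\,\frac{1-e^{-\rho^2/4}}{\rho^2/4}<e^{-\rho^2/4}.
\end{equation}
Hence
\begin{equation}\label{eq_contract}
P(\psi(K))\leq4\pi F(K),
\end{equation}
and the inequality is strict unless $x^\perp=0$ a.e. on $\partial K$.

\begin{proposition}[Gaussian odd map]\label{prop_gauss}
For every $c<\Upsilon$ there is a continuous odd map $X_c\to S^4$.
\end{proposition}

\begin{proof}
Choose $\Lambda<a<b<\Upsilon$ with $a<\pi/2$ and $c<b$. By \eqref{eq_contract} and Proposition \ref{prop_sphere} there is a continuous odd map $X_a\to S^4$. Extending it by Tietze's theorem, antisymmetrizing and normalizing, we obtain such a map on a neighborhood of $X_a$. No shrinker has entropy in $[a,b]$, so Lemma \ref{lem_deform} gives the assertion.
\end{proof}

\section{Convex sets and genus zero domains}\label{sec_models}

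Throughout this section, $\Lambda<c<2$, and $G$ is a continuous map from a neighborhood of $X_c\subset\cB$ to $S^4$ that is odd on $X_c$.

\subsection{Comparison of degrees}

Let $\cA_+$ consist of $\emptyset$, $\R^3$, and all convex sets bounded by a time slice of a flow listed in Theorem \ref{thm_main}. Let $\cA_-$ consist of their complements, and let $\cA=\cA_+\cup\cA_-\subset X_\Lambda$. By (F1), every time slice of an ancient boundary flow with entropy less than $\Upsilon$ lies in $\cA$, and $\cA_\pm$ are compact. The intersection $\cH=\cA_+\cap\cA_-$ consists of the half-spaces, $\emptyset$ and $\R^3$.

Let $\cR\subset\cA$ consist of $\cH$, the balls, and their complements. Stereographic projection identifies $\cR$ with the space of caps in $S^3$. Thus $\cR\cong S^4$, and taking complements is the antipodal map. The sets $\cR_\pm=\cR\cap\cA_\pm$ are reduced cones over $\cH\cong S^3$, hence closed four-balls.

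For $w\in\cB$ let $u=e^\Delta w$, and set
\begin{equation}
J(w)=(u,\nabla u,\Delta u)(0)\in\R^5.
\end{equation}
We call a point where $u=0$ and $\nabla u=0$ an \emph{event}. It is \emph{inward} if $\nabla^2u$ has negative trace and at least two negative eigenvalues, and \emph{outward} if the same holds for $-\nabla^2u$.

\begin{lemma}[convex events]\label{lem_event}
If $K\in\cA_+$ has an event at the origin, then it is inward.
\end{lemma}

\begin{proof}
Since $K\notin\cH$, it is a convex solid of revolution with bounded cross sections. The function $1+u$ is log-concave by Pr\'ekopa's theorem, so the origin is a maximum point and $\nabla^2u(0)\leq0$. The set of maximum points is convex and rotationally symmetric. It contains no disc orthogonal to the axis, because $u$ is analytic and tends to $-1$ at infinity in the plane of such a disc. So the origin lies on the axis. For a unit vector $e$ orthogonal to the axis, $\partial_e^2u(0)$ is a negative multiple of $\int_{\partial K}\langle x,e\rangle\langle\nu,e\rangle e^{-|x|^2/4}$, which is positive.
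\end{proof}

Hence $\cA_+$ and $\cA_-$ have open neighborhoods $\cN_+$ and $\cN_-$ in $\cB$ on which every event at the origin is inward and outward, respectively. In particular $J\neq0$ on $\cN:=\cN_+\cup\cN_-$, and we regard $J$ as a map $\cN\to S^4$.

\begin{proposition}[comparison of degrees]\label{prop_compare}
After shrinking $\cN_\pm$ the following holds. If $Y$ is a closed oriented four-manifold and $w:Y\to\cN$ is continuous with $\deg(G\circ w)=0$, then $\deg(J\circ w)=0$.
\end{proposition}

\begin{proof}
We first show that $G|_{\cA_+}$ is null-homotopic. For $R$ large, the sets $K\cap B_R$ with $K\in\cA_+$ lie in $X_c$ and are uniformly close to $K$. Consider the compact family $K\cap B_\rho$, where $K\in\cA_+$ and $0\leq\rho\leq R$.

The flow of a compact convex body becomes smooth instantly and shrinks to a round point \cite{ES,Huisken}. By comparison with dilates, it depends continuously on the body. If the volumes of some members of our family tend to zero, then so do their areas, since collapse to a two-dimensional set would force the entropy of $K$ to approach $2$. Their extinction times then tend to the initial time, because area decreases at rate at least $16\pi$. Hence the rescaled flows $(K\cap B_\rho)_\tau$ depend continuously on $(K,\rho,\tau)$. Along each of them $F$ decreases to a limit that is at most $4/e$. By compactness, there is a $T$ such that all $(K\cap B_\rho)_T$ lie in $X_c$. Thus $G|_{\cA_+}$ is homotopic to $K\mapsto G((K\cap B_R)_T)$, and letting $\rho$ decrease to $0$ gives a null-homotopy.

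By oddness, $G|_{\cA_-}$ is null-homotopic as well. The same holds for $J|_{\cA_\pm}$, since by Lemma \ref{lem_event} these maps omit a pole.

By Tietze's theorem there is a retraction $\varrho:\cA\to\cR$ with $\varrho(\cA_\pm)=\cR_\pm$. Let $h_t$ be a null-homotopy of $G|_{\cA_\pm}$. Following $h_t$ by the reverse of $h_t\circ\varrho$ connects $G$ to $G\circ\varrho$ on $\cA_\pm$. On $\cH$ this is a path followed by its own reverse, so by Borsuk's homotopy extension theorem it can be made stationary on $\cH$. Therefore $G\simeq G\circ\varrho$ on $\cA$, and in the same way $J\simeq J\circ\varrho$. Since spheres are absolute neighborhood retracts, $\varrho$ and both homotopies extend to $\cN$ after shrinking it. Hence
\begin{equation}
\deg(G\circ w)=\deg(G|_\cR)\deg(\varrho\circ w),\quad
\deg(J\circ w)=\deg(J|_\cR)\deg(\varrho\circ w).
\end{equation}
By Borsuk's theorem $\deg(G|_\cR)$ is odd, and the assertion follows.
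\end{proof}

We fix $\cN_\pm$ from now on.

\subsection{Counting events}

Let $w_s$ be a continuous path in $\cB$ with $w_s=-1$ outside a fixed compact set. We call it \emph{$r$-tame} if $w_s^{y,r}\in\cN$ for all $s$ and $y$. In this case all events of $u(s,\cdot)=e^{r^2\Delta}w_s$ are inward or outward, and
\begin{equation}
J(w_s^{y,r})=(u,r\nabla u,r^2\Delta u)(s,y).
\end{equation}
We perturb $u$, arbitrarily little in $C^0_sC^2_y$, so that it is smooth and there are finitely many events, at distinct values of $s$, each with $\partial_su\neq0$ and $\det\nabla^2u\neq0$. The events remain inward or outward.

At an event, the compact set $A_s=\{u(s,\cdot)\geq0\}$ gains a $p$-handle if $\partial_su>0$ and loses one if $\partial_su<0$, where $p$ is the number of positive eigenvalues of $\nabla^2u$. Thus $p\leq1$ at inward events and $p\geq2$ at outward events. We write $[b_i]$ and $[\chi]$ for the jumps of the Betti numbers and of the Euler characteristic of $A_s$ at an event. If $w_s$ is a given smooth domain and $r$ is small, then $A_s$ is isotopic to that domain.

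\begin{lemma}[event count]\label{lem_count}
For an $r$-tame loop, the signed number of preimages of $(0,0,0,0,-1)$ under the normalized map $(u,r\nabla u,r^2\Delta u)$ is $\pm\sum_{\mathrm{inward}}[b_1]$.
\end{lemma}

\begin{proof}
The preimages are the inward events. Up to a global sign, each is counted with $\operatorname{sign}(\partial_su\,\det\nabla^2u)=-[\chi]$. Inward events preserve $b_2$, and outward events preserve $b_0$. Since the jumps of $b_0$ around a loop add up to zero, we get $\sum_{\mathrm{inward}}[\chi]=-\sum_{\mathrm{inward}}[b_1]$.
\end{proof}

\subsection{Genus zero domains}

A \emph{genus zero domain} is a compact smooth domain, possibly empty, whose boundary components are spheres. Equivalently, it has $b_1=0$. A uniformly bounded family $\{K_z\}$ of such domains is \emph{regular} if, whenever $z_j\to z$, the area measures of the boundaries converge, and the characteristic functions converge locally uniformly off a closed null set. This allows a tube to shrink to an arc, or a ball to a point.

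\begin{proposition}[genus zero extension]\label{prop_fill}
Let $\{K_z\}$ be a regular family of genus zero domains over a closed cube $Z$, with $F(K_z)\leq c$ for $z\in\partial Z$. Then $z\mapsto G(K_z)$ extends continuously from $\partial Z$ to a map $Z\to S^4$.
\end{proposition}

\begin{proof}
For each $z$ choose a boundary flow starting at $K_z$ at time $-1$, and let $K_{z,\tau}$ be its rescaled flow. Let $\bar\mu$ be the union of the flows of the components of $\partial K_z$ given by (F6). Let $z_j\to z$, and let $(\mu_t,K(t))$ be a subsequential limit of the chosen flows. By regularity of the family and comparison with small spheres, this is a boundary flow starting at $K_z$.

By avoidance, the support of $\mu$ lies in that of $\bar\mu$. Every component of the complement of a level set flow meets the initial time slice \cite{White_topology}. So the sets $K(t)$ are determined by $K_z$, and $K_{z,\tau}$ is continuous in $(z,\tau)$.

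Next, $\mu_t\leq\bar\mu_t$ for a.e. $t$. Indeed, this holds as long as all Gaussian densities of $\mu$ are less than $2$, since then $\mu_t$ has multiplicity one. This is the case for a short time, because $\partial K_z$ is smooth. If the inequality holds up to time $t_*$, then the densities of $\mu$ at time $t_*$ are at most $\Lambda$. By upper semicontinuity and compactness, they stay less than $2$ slightly longer.

The density of $\bar\mu$ at the space-time origin is at most $\Lambda<c$. By the previous paragraph and monotonicity, each $z$ has a neighborhood and a time after which $K_{z',\tau}\in X_c$ for all $z'$ in that neighborhood. Hence there is a $T$ such that $z\mapsto G(K_{z,T})$ is defined on all of $Z$. On $\partial Z$ it is homotopic to $G(K_z)$ via $G(K_{z,\tau})$. This implies the assertion.
\end{proof}

\begin{lemma}[connecting path]\label{lem_path}
Let $K^0,K^1$ be genus zero domains that agree outside a compact subset of an open ball $B$, with boundaries transverse to $\partial B$. There is a constant $C$, independent of the parts of $K^0,K^1$ outside $B$, such that for all small $r$ there is a regular path $K_s$ of genus zero domains from $K^0$ to $K^1$ with the following properties.
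\begin{enumerate}
\item[(i)] $K_s\setminus B$ is constant, and $\mathrm{Area}(\partial K_s\cap B)\leq C$.
\item[(ii)] $F(K_s^{y,r})\leq c$ for all $s$ and $y$.
\item[(iii)] The path is cut into finitely many intervals by domains that do not depend on $r$. On each interval, either all $K_s^{y,r}$ lie in $\cN_+$ or all lie in $\cN_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the loop theorem, finitely many compressions turn $\partial K^i\cap B$ into a union of discs and spheres. By Alexander's theorem, an innermost sphere can be made round by an isotopy and then shrunk to a point. Two systems of disjoint discs in a ball that agree near the boundary are isotopic relative to it (see e.g. \cite{Hatcher}). Isotopies and shrinking round spheres clearly satisfy (i)--(iii). It remains to realize a compression.

For $a>0$, let $C_a=\{x_1^2+x_2^2\leq a^2x_3^2\}$. Let $N_a$ be the solid of revolution with radius $a\,h(x_3)$, where $h>0$ is smooth, $|h'|\leq1$, and $h(x_3)=|x_3|$ for $|x_3|\geq1$. Let $T_a$ be obtained from $C_a$ by replacing the tip of each half by the cap of an inscribed unit speed bowl, and smoothing the junction while keeping the profile concave. Both $N_a$ and $T_a$ agree with $C_a$ outside a compact set.

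These three solids have uniformly bounded area ratios. Their profiles have slope at most $2a$, except on the bowl caps, which exhaust the bowl as $a\to0$. So if $a\to0$, then any sequence of similar copies of them subconverges, together with its Gaussian area, to a solid bowl, a solid cylinder, or an element of $\cH$. We can therefore fix $a$ such that all their similar copies have Gaussian area at most $(\Lambda+c)/2$ and lie at a definite distance from the complement of $\cN_+$.

After an isotopy near the compressing disc, the domain or its complement agrees in a small ball with $\sigma_0N_a$, in suitable Euclidean coordinates. We choose $\sigma_0$ so small that $\sigma_0N_a$ and $\sigma_0T_a$ differ from $C_a$ only in the concentric ball of half the radius. Fix a compactly supported regular path from $N_a$ to $T_a$: deform $N_a$ to $T_a$ with a tube attached along the axis, and let the radius of the tube go to zero.

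Now follow $\sigma N_a$ from $\sigma=\sigma_0$ down to $\sigma=r^2$, then run the fixed path scaled by $r^2$, and then follow $\sigma T_a$ back up to $\sigma=\sigma_0$. At scale $r$, the middle part differs from $C_a$ by $o(1)$ as $r\to0$, both in $\cB$ and in Gaussian area. Away from the modified region, the sets $K_s^{y,r}$ are nearly flat. Thus (i)--(iii) hold for small $r$.
\end{proof}

\section{Least entropy shrinkers and one-sided flows}\label{sec_shrinker}

\subsection{Coarse properties}

A minimizing sequence for $\Upsilon$ subconverges to a cyclic $F$-stationary integral varifold with $F=\Upsilon$. By (F1) and (F2), this is a nonstandard smooth shrinker.

From now on, $\Sigma$ is \emph{any} smooth embedded shrinker with entropy $\Upsilon$. It is connected, since $\Upsilon<2$. Let $\Omega$ be a closed domain bounded by $\Sigma$, chosen to be compact if $\Sigma$ is compact, and let $\nu$ be its outward normal.

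\begin{lemma}[bounded geometry]\label{lem_geometry}
The function $|x|^2$ has no critical points on $\Sigma\setminus B_{R_0}$ for some $R_0$. The surface $\Sigma$ has finite genus $g\geq1$, bounded curvature, and a tubular neighborhood of fixed width.
\end{lemma}

\begin{proof}
Suppose that $x_j\to\infty$ are critical points. Let $R_j$ be the regularity scale of the flow $\sqrt{-t}\,\Sigma$ at $(x_j,-1)$. Since $|\mathbf H|(x_j)=|x_j|/2$, the vectors $R_jx_j$ are bounded. Rescaling by $1/R_j$ around $(x_j,-1)$, we obtain a nonflat limit flow with entropy less than $2$.

The invariance under parabolic dilations becomes, in the limit, invariance under space-time translations in the direction $(\lim R_jx_j,-2)$. So a tangent flow at $-\infty$ of the limit is static or splits off a line. It is standard by (F2) and (F3), and hence the limit is a bowl by (F1). Thus both principal curvatures at $x_j$ have the same sign and are comparable to $|x_j|$. Since $x_j=-2\mathbf H(x_j)$, it follows that $x_j$ is a nondegenerate local maximum of $|x|^2$ for large $j$.

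So outside a large ball all critical points are nondegenerate maxima. Each of them caps off one of the finitely many boundary circles, so there are only finitely many. This gives $R_0$ and finite topology. Then $g\geq1$ by (F3), and the curvature is bounded by (F5). Two sheets cannot come arbitrarily close to each other, since $\Upsilon<2$.
\end{proof}

The second variation of $F$ at $\Sigma$ is
\begin{equation}
Q(f)=\int_\Sigma\big(|\nabla f|^2-(|A|^2+\tfrac12)f^2\big)\,d\gamma,\qquad d\gamma=\tfrac1{4\pi}e^{-|x|^2/4}dA.
\end{equation}
Its spectrum is discrete, since $|A|$ is bounded and $\int|x|^2f^2d\gamma\leq C\|f\|_{H^1(\gamma)}^2$ \cite{CM_complexity}. By \cite{CM}, the function $H$ has eigenvalue $-1$, and $\nu_1,\nu_2,\nu_3$ have eigenvalue $-1/2$. By (F3), the $\nu_i$ are linearly independent, and the first eigenfunction $\varphi_1>0$ has eigenvalue less than $-1$.

Cutting off $\varphi_1$, we find $0\leq\varphi\in C_c^\infty(\Sigma)$ such that $Q$ is negative definite on the five-dimensional space
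\begin{equation}\label{eq_V}
V=\operatorname{span}\{\varphi,\nu_1,\nu_2,\nu_3,H\}.
\end{equation}
Let $\Omega_s$ be the domain bounded by the normal graph of $s\varphi$. Then the function $F(\Omega_s^{y,\sigma})$ has a nondegenerate local maximum at $(s,y,\sigma)=(0,0,1)$. Together with (F4) and \eqref{eq_bilip}, this yields, as in \cite{CM}, an $s_0>0$ such that for $|s|\leq s_0$
\begin{equation}\label{eq_max}
\sup F(\Omega_s^{y,\sigma})<\Upsilon\ \textrm{ outside any neighborhood of }(0,0,1).
\end{equation}
We fix a constant $c$ with
\begin{equation}\label{eq_c}
\max\big\{\Lambda,\Ent[\Omega_{-s_0}],\Ent[\Omega_{s_0}]\big\}<c<\Upsilon.
\end{equation}

For $R>R_0$ we \emph{cap off} $\Omega$ at radius $R$ as follows. Fix a point of $\partial B_R\setminus\Omega$. Each circle of $\Sigma\cap\partial B_R$ bounds a disc in $\partial B_R$ that avoids this point. Push these discs out to disjoint discs in $B_{R+1}\setminus B_R$, and smooth the corners. This gives a compact domain $\hat\Omega$ that agrees with $\Omega$ in $B_R$, whose boundary has genus $g$ and area $O(R^2)$. If $K$ agrees with $\Omega$ outside a compact subset of $B_R$, we define $\hat K$ using the same caps. If $\Sigma$ is compact, no caps are needed.

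\subsection{One-sided flows}

Let $K^\pm(t)$ be a boundary flow starting at $\Omega_{\pm s_0}$ at time $-1$, obtained as a limit of flows of capped domains for $R\to\infty$. Let $K_\tau^\pm$ be the rescaled flow. By \eqref{eq_c} and (F1), all singularities are spherical or cylindrical. In particular, almost every time is regular \cite{White_strat}.

\begin{lemma}[one-sided flows]\label{lem_onesided}
We have $K_\tau^-\subseteq\Omega\subseteq K_\tau^+$. For bounded $\tau$, the boundary $\partial K_\tau^\pm$ is, outside a compact set, a normal graph over $\Sigma$ that tends to zero in $C^2$ at infinity, uniformly in $\tau$. For large $\tau$, the ball $B_{R_0+2}$ is disjoint from $K_\tau^-$ and contained in $K^+_\tau$.
\end{lemma}

\begin{proof}
On a time interval $[-1,-\delta]$, the signed distance $d$ to $\sqrt{-t}\,\Sigma$ is smooth in a tubular neighborhood of fixed width, where $|\partial_td-\Delta d|\leq C|d|$. So the level sets $\{d=\pm\eps e^{2Ct}\}$ are strict barriers. A first contact at spatial infinity can be brought to a finite point by translating both flows and passing to a limit. This gives the inclusions. In any limit under translations to infinity the two initial surfaces agree, so the barriers apply on both sides. With the local regularity theorem \cite{White_regularity}, this gives the second assertion.

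For the last assertion, it suffices to show that the flows do not reach the space-time origin. If one of them did, then its tangent flow would be a standard shrinker $S$, and $\Sigma$ would lie on one side of $S$. To exclude this, let $\mathcal L=\Delta-\frac12\langle x,\nabla\rangle$ on $\Sigma$ and $q=x_1^2+x_2^2$. Then
\begin{equation}
\mathcal Lx_1=-\tfrac12x_1,\quad \mathcal L|x|^2=4-|x|^2,\quad \mathcal Lq\geq2-q,\quad \mathcal L\log q\leq\tfrac2q-1.
\end{equation}
After a rotation, integrating the appropriate one of these against $d\gamma$ shows that $\Sigma=S$, which is a contradiction.
\end{proof}

Fix a large time $\tau_0$ that is regular for both flows. For $0\leq\tau\leq\tau_0$, we cut off the graph functions at a large radius, so that $K_\tau^\pm$ agrees with $\Omega$ outside a compact subset of a fixed ball $B\supset B_{R_0+3}$ centered at the origin. By Lemma \ref{lem_geometry}, this modification is induced by diffeomorphisms whose bi-Lipschitz constants are as close to $1$ as we like. So by \eqref{eq_bilip}, the modified sets, still denoted by $K_\tau^\pm$, satisfy
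\begin{equation}\label{eq_cutoff}
\sup_{0\leq\tau\leq\tau_0}\Ent[K_\tau^\pm]<c.
\end{equation}

\begin{proposition}[loss of genus]\label{prop_genus}
Cap off at any radius beyond $B$. Then $\hat K^\pm_{\tau_0}$ are genus zero domains. For small $r$, the paths $\{\hat K^\pm_\tau\}_{0\leq\tau\leq\tau_0}$ are $r$-tame. After a homotopy through $r$-tame paths with fixed endpoints, the perturbations of $u$ can be chosen such that $b_1$ changes only at inward events along $\hat K^-_\tau$, and only at outward events along $\hat K^+_\tau$.
\end{proposition}

\begin{proof}
The paths are uniformly smooth for $\tau$ near $0$, and also in and beyond the cutoff region. Elsewhere, parabolic blowups at scales $r\to0$ subconverge to ancient boundary flows with entropy less than $\Upsilon$. The drift of the rescaled flow is bounded there, so it disappears in the limit. Hence the paths are $r$-tame for small $r$.

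By the same compactness, we can fix $h>0$ such that, for small $r$, the paths are joined through $r$-tame paths to their piecewise linear interpolations in $\cB$ with time steps between $hr^2/2$ and $hr^2$. At inward events, the blowup limits are nonflat flows of nonempty convex sets. These shrink strictly, so $u$ decreases over the time step. Thus for small $r$ we have $\partial_\tau u<0$ near inward events, and similarly $\partial_\tau u>0$ near outward events. This persists after mollifying in $\tau$ and making a $C^2$-small generic perturbation.

Consider now $\hat K^-_\tau$, and let $E_\tau=\R^3\setminus A_\tau$. At an inward event $E_\tau$ gains a $2$-handle or a $3$-handle. At an outward event it loses a $0$-handle or a $1$-handle. The group $H_1(\R^3\setminus\hat\Omega)$ is generated by push-offs of loops in $\Sigma\cap B_{R_0}$. We can therefore fix loops $\beta_i\subset B_{R_0+1}\setminus\Omega$ that generate $H_1(E_0)$ for small $r$. By Lemma \ref{lem_onesided}, they lie in $E_\tau$ for all $\tau$.

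We claim that they always generate $H_1(E_\tau)$. At an inward event, the map on $H_1$ from the earlier set to the later one is surjective, so the claim persists. At an outward event, the map from the later set to the earlier one is injective. It is also surjective, because the generators $\beta_i$ lie in the later set. So the claim persists, and outward events do not change $b_1(E_\tau)$. By Alexander duality, $b_1(E_\tau)=b_1(A_\tau)$.

Finally, $E_{\tau_0}$ contains $B_{R_0+1}$, where the $\beta_i$ are null-homologous. Hence $b_1(\hat K^-_{\tau_0})=0$. The argument for $\hat K^+_\tau$ is the same, with $A_\tau$ and $E_\tau$ exchanged.
\end{proof}

\section{The degree argument}\label{sec_degree}

With $c$ as in \eqref{eq_c}, let $\cZ$ be the closure in $\cB$ of the union of $X_c$, all sets $\Omega_s^{y,\sigma}$ with $|s|\leq s_0$, and their complements. By \eqref{eq_max}, this is a compact subset of $X_\Upsilon$.

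\begin{theorem}[obstruction]\label{thm_obstruction}
There is no continuous odd map $\cZ\to S^4$.
\end{theorem}

\begin{proof}
Suppose towards a contradiction that $G$ is such a map. Extend it to a neighborhood $\cU$ of $\cZ$ in $\cB$, and let $\cN\subseteq\cU$ be as in Proposition \ref{prop_compare}.

\smallskip
\noindent\emph{Step 1: The loop.} We form a loop $\{K_s\}_{s\in S^1}$ of bounded sets:
\begin{equation}
\hat\Omega_{s_0}\ \longrightarrow\ \hat\Omega_{-s_0}\ \longrightarrow\ \hat K^-_{\tau_0}\ \longrightarrow\ \hat K^+_{\tau_0}\ \longrightarrow\ \hat\Omega_{s_0}.
\end{equation}
The first arc consists of the domains $\hat\Omega_s$, and the second one is $\hat K^-_\tau$. The third one, parametrized by an interval $I_0\subset S^1$, is the path from Lemma \ref{lem_path}. The fourth one is the reverse of $\hat K^+_\tau$. All these sets agree outside $B$. We consider the family $K_s^{y,\sigma}$ over $S^1\times U$, where
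\begin{equation}
U=\{(y,\sigma)\,|\,|y|\leq L,\ r\leq\sigma\leq L\}.
\end{equation}
The boundary of $U$ is the union of the two three-balls $D_0=\{\sigma=r\}$ and $D_1=\{\sigma=L\}\cup\{|y|=L\}$.

We choose first $L$, then the capping radius $R$, and then $r$. As $L\to\infty$, the quantity $(\sigma^{-2}+\sigma^{-3})e^{-\operatorname{dist}(y,B)^2/4\sigma^2}$ tends to zero on $D_1$, uniformly in $r$. For fixed $L$, the caps change the family by $o(1)$ as $R\to\infty$, both in $\cB$ and in Gaussian area, again uniformly in $r$. Using \eqref{eq_c}, \eqref{eq_cutoff}, Lemma \ref{lem_path} and Proposition \ref{prop_genus}, we can thus arrange the following.
\begin{enumerate}
\item[(a)] $K_s^{y,\sigma}\in\cU$ for $s\notin I_0$ and $(y,\sigma)\in U$.
\item[(b)] $F(K_s^{y,\sigma})\leq c$ on $\partial(I_0\times U)$.
\item[(c)] For $(y,\sigma)\in D_1$, the convex hull of $\{K_s^{y,\sigma}\}_{s\in S^1}$ lies in $\cU$. For $(y,\sigma)\in\partial D_1$, it lies in $\cN$, and so close to $\cH$ that none of its elements has an event at the origin.
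\item[(d)] The loop is $r$-tame.
\end{enumerate}
Indeed, on $D_1$ the sets $K_s^{y,\sigma}$ are close to $\Omega_{s_0}^{y,\sigma}$ in $\cB$, and for $s\in I_0$ also in Gaussian area. On $\partial D_1$ we see a fixed smooth domain at the small scale $r$.

\smallskip
\noindent\emph{Step 2: The degree of $G$.} Consider the compact oriented five-manifold
\begin{equation}
N=(S^1\times U)\cup_{S^1\times D_1}(B^2\times D_1),
\end{equation}
where $B^2$ is the closed disc. Its boundary is $Y=(S^1\times D_0)\cup(B^2\times\partial D_1)$. Extend the family over each disc $B^2\times\{(y,\sigma)\}$ by coning linearly in $\cB$ to one member of the loop. This gives a continuous map $w:N\to\cB$, and $w(Y)\subset\cN$ by (c) and (d).

By (a)--(c), the map $G\circ w$ is defined outside the interior of $I_0\times U$. By (b) and Proposition \ref{prop_fill}, it extends to all of $N$. Hence $\deg(G\circ w|_Y)=0$, and Proposition \ref{prop_compare} yields
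\begin{equation}\label{eq_degzero}
\deg(J\circ w|_Y)=0.
\end{equation}

\smallskip
\noindent\emph{Step 3: The degree of $J$.} For small $r$, all events of the loop lie in $\{|y|<L\}$. By (c), the piece $B^2\times\partial D_1$ contains no preimage of $(0,0,0,0,-1)$. The homotopies from Proposition \ref{prop_genus} take place in the convex hull of the loop, so they do not affect these facts. Thus Lemma \ref{lem_count} gives
\begin{equation}
\deg(J\circ w|_Y)=\pm\sum_{\mathrm{inward}}[b_1].
\end{equation}
The first arc has no events. Along the second arc $b_1$ drops from $g$ to $0$, and only inward events contribute to this change. On each of the intervals of the third arc all events have the same type, and $b_1=0$ at both ends, so this arc contributes zero. Along the fourth arc inward events do not change $b_1$. Therefore $\deg(J\circ w|_Y)=\pm g\neq0$, contradicting \eqref{eq_degzero}.
\end{proof}

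\section{Proofs of the main results}\label{sec_conclusion}

\subsection{The threshold}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Proposition \ref{prop_gauss} gives $\omega\geq\Upsilon$. Since $\cZ\subseteq X_\Upsilon$, Theorem \ref{thm_obstruction} gives $\omega\leq\Upsilon$. The classification below $\omega$ now follows from (F1), and we saw in Section \ref{sec_shrinker} that $\Upsilon$ is attained.

Suppose towards a contradiction that $\Upsilon\leq\pi/2$. We claim that
\begin{equation}\label{eq_strict}
\sup_{K\in\cZ}P(\psi(K))<2\pi^2.
\end{equation}
By lower semicontinuity, it suffices to consider the sets in $X_c$ and the sets $\Omega_s^{y,\sigma}$. Since $H\not\equiv0$ on $\Sigma$, the inequality \eqref{eq_contract} is strict for $\Omega$. This gives the bound for $(s,y,\sigma)$ near $(0,0,1)$. For all other sets it follows from \eqref{eq_contract}, \eqref{eq_max} and $c<\Upsilon$. But \eqref{eq_strict} and Proposition \ref{prop_sphere} give a continuous odd map $\cZ\to S^4$, contradicting Theorem \ref{thm_obstruction}.
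\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_unique}]
By monotonicity, all tangent flows of the outer flow have entropy less than $\omega$. So they are standard, by Theorem \ref{thm_main}. Nonfattening then follows from \cite[Thm. 1.9]{CHH}.
\end{proof}

\subsection{Index and genus}

\begin{proof}[Proof of Theorem \ref{thm_genus}]
By \eqref{eq_V} the index is at least five. Suppose that it is larger. Then there is $f\in C_c^\infty(\Sigma)$ with $Q(f)<0$ that is $Q$-orthogonal to $V$. We use it to lower the family, in the manner of \cite{MN}.

Let $\Psi_\eta$ be the flow of a compactly supported extension of $f\nu$. The function $F(\Psi_\eta(\Omega_s^{y,\sigma}))$ has a nondegenerate local maximum at $(\eta,s,y,\sigma)=(0,0,0,1)$. By lower semicontinuity and \eqref{eq_max}, the elements of $\cZ$ close to $\Omega$ are sets $\Omega_s^{y,\sigma}$ with parameters close to $(0,0,1)$. Choose a small continuous function $\eta\geq0$ on $\cZ$ that is invariant under taking complements, positive at $\Omega$, and supported near $\Omega$ and its complement. Then $K\mapsto\Psi_{\eta(K)}(K)$ is a continuous odd map $\cZ\to X_{c'}$ for some $c'<\Upsilon$. Together with Proposition \ref{prop_gauss}, this contradicts Theorem \ref{thm_obstruction}.

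So the index is five. In particular, the second eigenvalue of $Q$ is $-1$, and its eigenspace is spanned by $H$.

By (F5), each class in $H^1(\Sigma;\R)$ has a closed representative in $L^2(\gamma)$. Projecting it orthogonally to $dC_c^\infty(\Sigma)$ preserves its periods. This gives a space of dimension $b_1(\Sigma)$ of $L^2(\gamma)$-forms $\alpha$ that are closed and $\gamma$-coclosed. We regard them as tangent vector fields. The Bakry-\'Emery tensor of $\Sigma$ is $\frac12-A^2$, which is bounded. So the Bochner formula, with the usual cutoff argument, gives
\begin{equation}
\int|\nabla\alpha|^2\,d\gamma=\int\big(|A\alpha|^2-\tfrac12|\alpha|^2\big)\,d\gamma.
\end{equation}
Let $\xi=\nu\times\alpha:\Sigma\to\R^3$. Then $\sum_i|\nabla\xi_i|^2=|\nabla\alpha|^2+|A\xi|^2$ and $|A\alpha|^2+|A\xi|^2=|A|^2|\alpha|^2$. Hence
\begin{equation}\label{eq_forms}
\sum_{i=1}^3Q(\xi_i)=-\sum_{i=1}^3\int\xi_i^2\,d\gamma.
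\end{equation}

If $b_1(\Sigma)\geq4$, we can choose $\alpha\neq0$ such that all three $\xi_i$ are orthogonal to $\varphi_1$. Then \eqref{eq_forms} forces $\xi=He$ for a constant vector $e\neq0$. Since $\xi$ is tangent and $\Sigma$ is analytic, $\langle e,\nu\rangle\equiv0$. So $\Sigma$ splits off a line, contradicting (F3).

Thus $b_1(\Sigma)\leq3$. Now $b_1(\Sigma)=2g$ if $\Sigma$ is compact, and $b_1(\Sigma)=2g+k-1$ if it has $k\geq1$ ends. Since $g\geq1$, we conclude that $g=1$ and $k\leq2$.
\end{proof}

\end{document}
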